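\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{example}[thm]{Example}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\hd}{\dim_{\mathrm H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\bias}{bias}

\title{Distance sets, dilations, \\ and intervals above half the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
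The strong form of Falconer's conjecture predicts that a compact set in $\R^d$ of Hausdorff dimension greater than $d/2$ determines an interval of distances. The positive measure form is now a theorem, but for intervals the published threshold is still $(d+1)/2$. We reach the sharp threshold $d/2$, in all large dimensions, for measures which do not concentrate near half-dimensional planes: their squared distances have a H\"older continuous density. Consequently, any compact set with no interval of distances is the union of a set of dimension at most $d/2$ and a set which is, in a covering sense, an $o(d)$-parameter family of half-dimensional planes. The main tool is a sum-product estimate which improves with the ambient dimension.
\end{abstract}

\section{Introduction}

\subsection{Frostman measures and plates}

Lower bounds for Hausdorff dimension are witnessed by measures which give little mass to balls. We will ask the same measure to give little mass to one further family of sets, the neighbourhoods of half-dimensional planes. We first fix the terminology, and refer to \cite{mattila} for the Hausdorff dimension $\hd$, the packing dimension $\dim_{\mathrm P}$ and Frostman's lemma.

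\begin{defn}
A \emph{plate of width $r$} in $\R^d$ is the open $r$-neighbourhood of an affine plane of dimension $\lfloor d/2\rfloor$. A compactly supported Borel probability measure $\mu$ on $\R^d$ is \emph{$s$-Frostman} if $\mu(B)\leq C_\mu r^s$ for all $r>0$ and all balls $B$ of radius $r$. It is \emph{$\kappa$-spread} if $\mu(W)\leq C_\mu r^\kappa$ for all $r>0$ and all plates $W$ of width $r$.
\end{defn}

Thus $\mu$ is $\kappa$-spread when its orthogonal projections onto $\lceil d/2\rceil$-dimensional subspaces are $\kappa$-Frostman with a common constant. If $s>d/2$, then almost all of these projections have dimension at least $d/2$, by the Marstrand--Mattila theorem. We will only need $\kappa$ to be a small fraction of $d$. The corresponding notion for sets is the following.

\begin{defn}
The \emph{plate dimension} of $F\subseteq\R^d$ is the infimum of those $\kappa>0$ for which $F$ can be covered by countably many plates, of widths $r_i$, with $\sum r_i^\kappa$ arbitrarily small.
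\end{defn}

Finally, a \emph{weak tangent} to a compact set $F$ is a limit, in the Hausdorff metric, of sets $T_k(F)\cap[0,1]^d$, where the $T_k$ are similarities. Throughout the paper $C$, and the constants implied by $O(\cdot)$, are absolute. In particular they do not depend on $d$.

\section{Results}

\subsection{Distance sets}

Write $D(F)=\{|x-y|:x,y\in F\}$. The problem of bounding the size of $D(F)$ in terms of the dimension of $F$ originates in \cite{falconer}. We are concerned with the following strong form, recorded for example in \cite[Conjecture 2.1]{fraser}.

\begin{conj}\label{conj}
If $d\geq2$ and $F\subseteq\R^d$ is compact with $\hd F>d/2$, then $D(F)$ contains an interval.
\end{conj}

Several weaker statements are now known. The Assouad dimension analogue was proved by Fraser in the plane \cite{fraser}, and Shmerkin and Wang treated this analogue, and sets of equal Hausdorff and packing dimension, in all dimensions \cite{sw}. Recently OpenAI proved that $\hd F>d/2$ forces $D(F)$ to have positive Lebesgue measure \cite{openai}. Burstein, Iosevich and Yavicoli then showed that $D(F)$ carries a density in $L^p$ for some $p>1$ \cite{biy}. These results do not produce intervals, for which one needs control at \emph{every} distance. Mattila and Sj\"olin obtained an interval when $\hd F>(d+1)/2$ \cite{ms}. This remains the published threshold for general sets, see the discussion in \cite{pp}, although more is known for special sets such as Cartesian products \cite{kps}. Our main result reaches the conjectured exponent.

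\begin{thm}\label{main}
There is an absolute constant $C_0$ with the following property. Let $0<\alpha\leq1/2$, $d\geq\alpha^{-C_0}$ and $s>d/2$. If $\mu$ is an $s$-Frostman and $\alpha d$-spread measure on $\R^d$, then the image of $\mu\times\mu$ under $(x,y)\mapsto|x-y|^2$ has a H\"older continuous density. In particular, $D(\operatorname{supp}\mu)$ contains an interval.
\end{thm}

The proof occupies Sections \ref{secres}--\ref{secmain}. The bound on $d$ does not depend on $s$, so $s$ may be arbitrarily close to $d/2$ in a fixed space. One may take $\alpha d=d^{1-1/C_0}$. The theorem has a consequence for arbitrary compact sets, which we derive in Section \ref{secsets}.

\begin{thm}\label{sets}
Let $0<\alpha\leq1/2$ and $d\geq(\alpha/2)^{-C_0}$. If $F\subseteq\R^d$ is compact and $D(F)$ contains no interval, then $F$ is the union of a set of Hausdorff dimension at most $d/2$ and a set of plate dimension at most $\alpha d$.
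\end{thm}

Here are two situations in which no hypothesis on measures is needed. Note that the set in the first need not have any product structure of its own.

\begin{cor}\label{cor}
Let $0<\alpha<1/4$ and $d\geq\alpha^{-C_0}$, and let $F\subseteq\R^d$ be compact with $\hd F>d/2$. Then $D(F)$ contains an interval in each of the following cases.
\begin{enumerate}
\item $F\subseteq A^d$ for some $A\subseteq\R$ with $\dim_{\mathrm P}A<1-2\alpha$.
\item Every weak tangent to $F$ meets every $\lfloor d/2\rfloor$-plane in a set of Hausdorff dimension less than $(1/2-2\alpha)d$.
\end{enumerate}
\end{cor}

Falconer's lattice examples satisfy our additional hypothesis, so the exponent in Theorem \ref{main} cannot be lowered.

\begin{example}\label{sharp}
For all $d\geq2$ and $s<d/2$ there is an $s$-Frostman, $d/5$-spread measure on $\R^d$ whose support has a distance set of Lebesgue measure zero.
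\end{example}

The corollary and the example are treated in Section \ref{seccor}.

We do not settle Conjecture \ref{conj}. Low dimensions are not covered, nor are sets of small plate dimension. The latter require a further idea, because our proof applies equally to indefinite quadratic forms, for which some such exception is necessary. Indeed, on $\R^k\times\R^k\times\R$ the form $u\cdot v+x^2$ takes a null set of values on the differences of $[0,1]^k\times\{0\}\times A$ whenever $A-A$ is null, and such a set $A$ can have dimension arbitrarily close to $1$.

\subsection{Dilations}

A large Fourier coefficient of the distance measure forces $\mu$ to resemble a lattice. Many large coefficients force this lattice to be almost invariant under many dilations. Our second topic is a bound for the number of such dilations. For bounded $\Gamma\subseteq\R^n$, let $N(\Gamma)$ be the number of unit lattice cubes meeting $\Gamma$.

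\begin{defn}
Fix $0<\beta\leq1/4$ and let $K,\rho\geq1$. A bounded Borel set $\Gamma\subseteq\R^n$ is a \emph{$(K,\rho)$-body} if:
\begin{enumerate}
\item[(B1)] $N(\Gamma)\geq K^{-1}\rho^{n/2}$ and $N(\Gamma-\Gamma)\leq K\rho^{n/2}$;
\item[(B2)] $N(\Gamma\cap B)\leq Kr^{n/2}$ for every ball $B$ of radius $r\geq1$;
\item[(B3)] $N(\Gamma\cap\mathcal E)\leq K\vol(\mathcal E)^{1/2}\,r^{(1/4-\beta)n}$ for every $r\geq1$ and every ellipsoid $\mathcal E$ with semi-axes in $[1,r]$.
\end{enumerate}
\end{defn}

Condition (B3) rules out a ball in a subspace of dimension $n/2$, which is almost invariant under all dilations.

\begin{thm}\label{dil}
For all $n$, $\beta$ and $\Lambda\geq1$ there is $K_0$ with the following property. Let $\Gamma\subseteq\R^n$ be a $(K,\rho)$-body of diameter at most $\Lambda\rho$, where $K\geq\max\{K_0,e^{\sqrt{\log\rho}}\}$. Then
\[
\big\{\theta\in[-\Lambda,\Lambda]\ :\ N(\Gamma+\theta\Gamma)\leq K\rho^{n/2}\big\}
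\]
can be covered by $K^{\beta^{-C}/n}$ intervals of length $1/\rho$.
\end{thm}

We prove this in Section \ref{secdil}. The essential feature is the factor $1/n$ in the exponent. It has the correct order, as one sees from a lattice and rationals $\theta$ of height about $K^{1/n}$.

The connection between distance sets and sum-product estimates is due to Katz and Tao \cite{kt} and Bourgain \cite{bourgain}. The closest relative of Lemma \ref{gauss}(c) below is Hochman's inverse theorem for entropy \cite{hochman}, and conditional variances of smoothed measures are used in a similar spirit by Kittle and Kogler \cite{kk}. We use Gaussian smoothing because it gives constants independent of $n$. Lemma \ref{reflect} is a stability statement suggested by Mann's theorem on sumsets \cite{mann}.

\section{Remaining proofs}

\subsection{Dilations}\label{secdil}

\subsubsection{Gaussian smoothing}

We write $h$ for differential entropy, $I$ for mutual information, $\|\cdot\|_1$ for the trace norm and $\preceq$ for the usual order on symmetric matrices. By the triangle inequality,
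\begin{equation}\label{tn}
\|E\|_1\leq\tr E+2\tr E'\qquad\text{whenever $E'\succeq0$ and $E+E'\succeq0$.}
\end{equation}
Let $G$ be a standard Gaussian vector in $\R^n$, independent of all other variables. For a bounded random vector $Z$ and an invertible matrix $S$, put
\[
H(Z;S)=h(Z+SG)-h(SG),\qquad\Sigma=\Cov(G\mid Z+SG),\qquad M(Z;S)=\E\Sigma .
\]
Then $H(Z;S)=I(Z;Z+SG)$ and $0\preceq M(Z;S)\preceq\Id$, and both are smooth in $S$. Multiplying $S$ on the right by an orthogonal matrix preserves $H$ and conjugates $M$. We use three standard identities for Gaussian channels \cite{gsv,pv,payaro}. For symmetric $U$,
\begin{equation}\label{immse}
\frac{d}{dt}\Big|_{0}H\big(Z;S(\Id+tU)\big)=-\tr\big(UM(Z;S)\big),\qquad
\frac{d}{dt}\Big|_{0}M(Z;e^tS)=2\E(\Sigma^2-\Sigma).
\end{equation}
Third, if $\psi=G-\E[G\mid Z+SG]$ is regarded as a function of $(Z,G)$, then its Jacobian matrix in $G$ is $\Sigma$. A piecewise smooth path of matrices is \emph{increasing} if $\dot S=SU$ with $U\succeq0$.

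\begin{lma}\label{gauss}
Let $X$ be a bounded random vector with bounded density and let $X'$ be an independent copy. Write $M(S)=M(X;S)$ and $c(\theta)=h(X+\theta X')-h(X)$. There are matrices $A_\theta(S),B_\theta(S)\succeq0$ such that the following hold.
\begin{enumerate}
\item[(a)] Along any increasing path, $\int\tr(UA_\theta(S))$ and $\int\tr(UB_\theta(S))$ are at most $c(\theta)$.
\item[(b)] If $\zeta=\theta'-\theta>0$, then $M(S)-M(S/\zeta)+A_\theta(S/\zeta)+B_{\theta'}(S)\succeq0$.
\item[(c)] If $P(t)=M(e^tS)$, then $\int_\R\big(\tr(P-P^2)+\|P'\|_1\big)\leq C(c(-1)+n)$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $Y_\theta=X+\theta X'$, so that $c(\theta)=I(X';Y_\theta)$, and define
\[
A_\theta(S)=M(S)-\E\Cov(G\mid X'+SG,\,Y_\theta),\qquad B_\theta(S)=M(Y_\theta;S)-M(S).
\]
Additional conditioning decreases expected covariance, and $M(S)=\E\Cov(G\mid Y_\theta+SG,X')$. Hence both matrices are positive semi-definite. By \eqref{immse}, also applied conditionally on $Y_\theta$, the integrands in (a) are the rates of decrease of $I(X'+SG;Y_\theta)$ and $I(X';Y_\theta+SG)$. Both quantities lie in $[0,c(\theta)]$ by data processing, which gives (a).

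For (b), note that $Y_{\theta'}+SG=Y_\theta+\zeta(X'+\zeta^{-1}SG)$. Therefore
\[
\E\Cov(G\mid X'+\zeta^{-1}SG,\,Y_\theta)\preceq M(Y_{\theta'};S),
\]
which is the claim.

For (c), fix $t$, write $S_t=e^tS$ and $a=\tr A_{-1}(S_t)$, and let $\psi,\psi'$ be the functions above for $X$ and $X'$, with the matrix $S_t$ and the same $G$. Observing $(X'+S_tG,Y_{-1})$ is the same as observing both $X+S_tG$ and $X'+S_tG$. By Pythagoras and symmetry, the conditional expectation of $G$ given both is at $L^2$ distance $\sqrt a$ from its conditional expectation given either. Hence $\E|\psi-\psi'|^2\leq4a$, that is,
\[
\E\big|\psi-\E[\psi\mid G]\big|^2\leq2a .
\]
Expand $\psi=\psi_0+\Psi G+\psi_2$ in Hermite polynomials of $G$, where $\psi_0$ and $\Psi$ depend only on $X$, and $\psi_2$ contains the terms of degree at least two. We have $\E\psi_0=0$ and, by Gaussian integration by parts, $\E\Psi=\E\Sigma=P$. Using Hilbert--Schmidt norms, it follows that $\E|\psi_0|^2+\E|\Psi-P|^2\leq2a$. Moreover,
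\[
\tr P=\E|\psi|^2=\E|\psi_0|^2+\E|\Psi|^2+\E|\psi_2|^2,\qquad
\E\tr\Sigma^2=\E|\nabla_G\psi|^2\geq\E|\Psi|^2+2\E|\psi_2|^2 .
\]
Subtracting and using \eqref{immse} gives $\E|\psi_2|^2\leq\frac12\tr P'+2a$. Since $\E|\Psi|^2=\tr P^2+\E|\Psi-P|^2$, we obtain
\[
\tr(P-P^2)\leq4a+\tfrac12\tr P' .
\]
Finally, $\E\Sigma^2\succeq P^2$ gives $P'+2(P-P^2)\succeq0$, so $\|P'\|_1\leq\tr P'+4\tr(P-P^2)$ by \eqref{tn}. Integrate these two inequalities, using (a) and $0\leq\tr P\leq n$.
\end{proof}

\subsubsection{A lemma on reflections}

Each pair of dilations will show that the fine scales of $\Gamma$ reproduce its coarse scales. The next lemma bounds the number of ways in which this can happen. Without hypothesis (iv) one loses a logarithm, and with it the exact threshold in Theorem \ref{main}.

\begin{lma}\label{reflect}
Let $0<c\leq1/2$, $\ell\geq1$ and $w\geq100\ell/c$. Let $P,T$ be $C^1$ maps from $[0,\infty)$ to the unit ball of a finite-dimensional normed space, and let $\tau$ be a linear functional of norm at most $1$. Let $J\subseteq[w,\infty)$ be finite and $1$-separated. Put $E_g(y)=P(y)-T(g-y)$, and split $J$ into \emph{blocks} $J_v=J\cap[v,1.01v)$, where $v$ runs over the powers of $1.01$. Suppose that
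\begin{enumerate}
\item[(i)] $\int_0^\infty\|P'\|\leq\ell$;
\item[(ii)] $\int_0^w\|P-\Pi\|\geq cw$ for every vector $\Pi$;
\item[(iii)] $\int_0^g\|E_g\|\leq\ell$ for every $g\in J$;
\item[(iv)] $\sum_v\max_{g\in J_v}\int_{v/4}^{v/2}\big(\|E_g\|-\tau E_g\big)\leq\ell$, the sum being over non-empty blocks.
\end{enumerate}
Then $\#J\leq c^{-C}\ell$.
\end{lma}

\begin{proof}
In this proof the constants implied by $\lesssim$ are at most $c^{-C}$, and empty blocks are ignored. If $g<g'$ lie in $J$ and $z=g'-g$, then (iii) gives
\begin{equation}\label{period}
\int_0^g\|P(y+z)-P(y)\|\,dy\leq2\ell,\qquad\int_0^g\|T(y+z)-T(y)\|\,dy\leq2\ell .
\end{equation}
Call $[p,p+w]$ a \emph{copy} if its \emph{error} $\int_0^w\|P(p+y)-P(y)\|\,dy$ is at most $6\ell$. Let $G_v$ be a maximal $w$-separated subset of $J_v$ and let $k_v=\#G_v$. For an interval $I\subseteq[0,\min J_v]$ put
\[
e_v(I)=\int_I\|P'\|+\max_{g\in J_v}\int_I\|E_g\|\ \leq\ 2\ell .
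\]

\emph{Step 1. If $I$ contains $m\geq1$ non-overlapping copies, then}
\begin{equation}\label{block}
\#J_v\lesssim k_v\,e_v(I)/m .
\end{equation}
Put $w'=cw/24\geq1$ and $e=e_v(I)$. It suffices to show that $\#J'\lesssim e/m$ whenever $J'\subseteq J_v$ has diameter at most $w'$. Shorten each copy to $W_p=[p,p+w-3w']$, and define a pseudometric on $[0,3w']$ by
\[
\mathsf d(a,a')=\sum_p\int_{W_p}\|P(y+a)-P(y+a')\|\,dy .
\]
This is at most $e$ if $|a-a'|\leq1$, and at most $2e$ if $a-a'\in J'-J'$. So the closed $\mathsf d$-ball of radius $3e$ about any $a\in[0,w']$ contains $a+(J'-\min J')+[0,1]$, which has measure $\#J'$. Let $\Delta=\max_{a\in[0,w']}\mathsf d(0,a)$. By continuity there are at least $\Delta/(7e)$ disjoint balls of this kind, whence $\Delta\,\#J'\leq21ew'$.

On the other hand, (ii) gives $\int_{W_p}\|P-\Pi\|\geq cw-6\ell-6w'\geq cw/2$ when $\|\Pi\|\leq1$. Splitting each shift into at most $25/c$ shifts of length at most $w'$, we get
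\[
\frac{mcw^2}{4}\leq\sum_p\int_{W_p}\int_{W_p}\|P(y)-P(y')\|\,dy\,dy'\leq2w\cdot\frac{25}{c}\,\Delta .
\]
Thus $\Delta\gtrsim mw$, and \eqref{block} follows.

\emph{Step 2. Finding copies.} Suppose that $J_v$ is the $i$th block in increasing order. Then $J\cap[0,\min J_v]$ contains $\gtrsim i$ elements with successive ratios at least $10$. Their positive differences are $w$-separated and, by \eqref{period}, are left endpoints of copies. Using $[0,w]$ when $i$ is small, we find $\gtrsim i^2$ non-overlapping copies in $[0,\min J_v]$. By \eqref{block}, the blocks with $k_v=1$ contain $\lesssim\ell$ points in total.

For each remaining block let $z_v\in[w,v/100]$ be the least distance between two points of $G_v$, and put $\delta_v=k_vz_v/v\leq1$. Sort these blocks into \emph{groups} according to the dyadic interval containing $z_v$, and suppose that $v$ is in the $i$th group in increasing order. From the earlier groups select values $z_{v'}\leq z_v/10$ with successive ratios at least $10$. By \eqref{period}, the sum of two different selected values is the left endpoint of a copy with error at most $4\ell$. As before, this gives $\gtrsim i^2$ non-overlapping copies in $[0,z_v]$.

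Translating such a copy by any multiple of $z_v$, within $[0,v]$, adds at most $2\ell$ to its error. This follows by telescoping \eqref{period}, since the successive translates do not overlap. Hence every interval $I_v\subseteq[0,v]$ of length at least $v/8$ contains $\gtrsim i^2v/z_v$ non-overlapping copies, and
\[
\#J_v\lesssim i^{-2}\delta_v\,e_v(I_v).
\]
It remains to choose the $I_v$ so that $\sum\delta_ve_v(I_v)\lesssim\ell$ within each group.

\emph{Step 3. Summing over a group.} Let $u$ maximise $\delta_vv^{1/10}$ over the group, and put $\delta=\delta_u$ and $g_0=\min J_u$. Since $\delta_v\leq\delta(u/v)^{1/10}$, the blocks with $v\geq10^{-4}\delta^4u$ satisfy $\sum\delta_v\lesssim1$, which is enough for them. Fix a block $v<10^{-4}\delta^4u$ in the group. Note that $z_u\leq2z_v\leq v/50$.

For each $y\in[z_u,u/100]$, the set $G_u-G_u$ meets $[\delta y/2,y]$. Indeed, if $\delta y\leq2z_u$ we may use $z_u$. Otherwise some interval of length $y$ contains at least $k_uy/u=\delta y/z_u>2$ points of $G_u$, and we use the two extreme ones. Taking a multiple of this difference and using \eqref{period}, we obtain a length $z\in[y/2,y]$ such that, for $f\in\{\tau P,\tau T\}$,
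\begin{equation}\label{var}
x\mapsto\int_x^{x+z}f\quad\text{has total variation at most $4\ell/\delta$ on $[0,g_0-z]$.}
\end{equation}
Choose such lengths $z\in[v/8,v/4]$ and $z'\in[\sqrt{uv}/2,\sqrt{uv}]$, and let $I_v=[v/4,v/4+z]$.

By \eqref{var} for $z'$ and (iii) for $g_0$, there is a number $\sigma$ such that both $\tau P$ and $\tau T$ have integral $\sigma+O(\ell/\delta)$ over every interval of length $z'$ in $[0,g_0]$. Write $F(x)=\int_x^{x+z}f$. By Fubini, for $0\leq x\leq u/2$ the mean of $F$ over $[x,x+z']$ is $(z/z')(\sigma+O(\ell/\delta))$. Therefore
\begin{equation}\label{mean}
|F(x)-z\sigma/z'|\leq\int_x^{x+z'}|F'|+O\big(\ell\delta^{-1}\sqrt{v/u}\big).
\end{equation}
Let $q$ be uniform on $G_u-\min G_u$ and put $\omega_f(y)=\E|f(y+q)-f(y)|$. This function does not depend on $v$, and $\int_0^u\omega_f\leq2\ell$ by \eqref{period}. Given $[x,x+z]\subseteq[v/4,v]$, apply \eqref{mean} at $x+q$ and average. Any given point lies in $[x+q,x+q+z']$ with probability at most $2z'/(z_uk_u)=2z'/(\delta u)$. Hence, by \eqref{var},
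\[
|F(x)-z\sigma/z'|\leq\int_{v/4}^v\omega_f+O\big(\ell\delta^{-2}\sqrt{v/u}\big).
\]
For $g\in J_v$ apply this to $\tau P$ on $I_v$ and to $\tau T$ on $g-I_v$. The main terms cancel, and
\[
\int_{I_v}\tau E_g\leq\int_{v/4}^v(\omega_{\tau P}+\omega_{\tau T})+O\big(\ell\delta^{-2}\sqrt{v/u}\big).
\]
The intervals $[v/4,v]$ have bounded overlap, so the right side sums to $O(\ell)$ over $v<10^{-4}\delta^4u$. Together with (i) and (iv), this gives $\sum e_v(I_v)=O(\ell)$ over these blocks.
\end{proof}

\subsubsection{Proof of Theorem \ref{dil}}

Put $L=\log K$. We take $K_0$ so large that $L/n$ exceeds every constant depending only on $n,\beta,\Lambda$ which arises, and also exceeds $(\log L)^2$. Let $\Theta$ be a $1/\rho$-separated subset of the set in the theorem, of diameter at most $1$. It suffices to prove that $\log\#\Theta\leq\beta^{-C}L/n$.

Let $X$ be uniformly distributed on the unit cubes meeting $\Gamma$, and use the notation of Lemma \ref{gauss}. Since entropy is at most the logarithm of the volume of the support, $c(\theta)=O(L)$ for $\theta\in\Theta\cup\{-1\}$. Define
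\[
\Phi(S)=H(X;S)+\tfrac12\log|\det S|-\tfrac n2\log\rho .
\]
Up to additive constants depending on $n$ and $\Lambda$, we have $H(X;\Id)\leq\log N(\Gamma)$ and $H(X;\rho\,\Id)\leq0$. If the singular values of $S$ are at least $1$, then the density of $X+SG$ is at most a constant times $\sup_{\mathcal E}N(\Gamma\cap\mathcal E)/(N(\Gamma)|\det S|)$, where $\mathcal E$ runs over translates of the image of the unit ball under $S$. Thus (B1)--(B3) give, for $u\geq0$,
\begin{gather}
\Phi(\Id),\ \Phi(\rho\,\Id)\leq CL,\qquad\Phi(e^u\Id)\geq-CL,\label{phi1}\\
\Phi(S)\geq-(1/4-\beta)nu-CL\quad\text{if $S$ has singular values in $[1,e^u]$.}\label{phi2}
\end{gather}

\emph{Pairs of dilations.} Let $\theta<\theta'$ lie in $\Theta$ and put $\zeta=\theta'-\theta$. We call $u=\log(\rho\zeta)\in[0,\log\rho]$ the \emph{scale} of the pair. Let $\mathcal D(S)\succeq0$ be the matrix in Lemma \ref{gauss}(b). By \eqref{immse} and Lemma \ref{gauss}(a), along any increasing path from $\Id$ to $e^u\Id$,
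\[
0\leq\int\tr(U\mathcal D(S))\leq\Phi(\Id)-\Phi(e^u\Id)-\Phi(\zeta^{-1}\Id)+\Phi(\rho\,\Id)+CL .
\]
Hence \eqref{phi1} gives
\begin{equation}\label{pair}
\Phi(e^u\Id)\leq CL\qquad\text{and}\qquad\int\tr(U\mathcal D(S))\leq CL .
\end{equation}
If the scales of pairs in a subset of $\Theta$ meet only $k$ of the intervals $[j,j+1)$, $j\in\mathbb Z$, then that subset has at most $3^k$ elements. Indeed, the largest size of a part of diameter less than $e^j/\rho$ at most triples when $j$ increases by one, and is unchanged if no scale lies in $[j,j+1)$. Fix a large absolute constant $C_1$. By this observation we may assume that some scale is at least $\beta^{-C_1}L/n$. Let $u_0$ be the least such scale.

\emph{Choosing the shape of the noise.} We claim that there are $w\in[\beta u_0/10,u_0]$ and a positive definite $S_0$, with eigenvalues in $[1,e^{u_0-w}]$, such that $P(y)=M(e^yS_0)$ satisfies
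\begin{equation}\label{nonconst}
\int_0^w\|P-\Pi\|_1\geq\beta nw/10\qquad\text{for every matrix }\Pi .
\end{equation}
Put $b=\beta u_0/10$. By the choice of $C_1$, terms of size $CL$ are negligible compared with $\beta nb$. If $\Phi(e^{u_0/2}\Id)\geq nb$, take $S_0=\Id$ and $w=u_0$. Then \eqref{nonconst} follows from
\[
\int_{u_0/2}^{u_0}\tr P-\int_0^{u_0/2}\tr P=2\Phi(e^{u_0/2}\Id)-\Phi(\Id)-\Phi(e^{u_0}\Id)\geq nb .
\]
Otherwise let $\overline M(S)$ and $\overline\Phi(S)$ be the means of $M(e^yS)$ and $\Phi(e^yS)$ over $y\in[0,b]$, so that $|\overline\Phi-\Phi|\leq nb/2$. Solve
\[
\dot S=S\big(2\overline M(S)-\Id\big),\qquad S(0)=e^{u_0/2}\Id,
\]
up to time $u_0/2-b$. The bracket has operator norm at most $1$, so the singular values of $S$ stay in $[1,e^{u_0-b}]$. By \eqref{immse}, the derivative of $\overline\Phi$ along this path is $-n/2+2\tr(\overline M-\overline M^2)$. Using \eqref{phi2} at the endpoint,
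\[
2\int\tr(\overline M-\overline M^2)\geq\beta nu_0-\tfrac52nb-CL\geq\beta nu_0/2 .
\]
So $\tr(\overline M-\overline M^2)\geq\beta n/2$ at some point $S$ of the path. Take $S_0=(SS^{\mathsf T})^{1/2}$ and $w=b$. The function $\Pi\mapsto\tr(\Pi-\Pi^2)$ is $1$-Lipschitz for the trace norm on $0\preceq\Pi\preceq\Id$. Hence Lemma \ref{gauss}(c) gives
\[
\int_0^w\|P-\overline M(S_0)\|_1\geq\beta nw/2-CL\geq\beta nw/4 .
\]
Replacing the mean $\overline M(S_0)$ by another constant loses at most a factor $2$, which proves the claim.

\emph{Counting.} Put $S_1=\rho e^{w-u_0}S_0$ and $T(x)=M(e^{-x}S_1)$. To a pair $\theta<\theta'$ of scale $u\geq u_0$ associate $g=u-u_0+w\geq w$. Then $e^yS_0/\zeta=e^{-(g-y)}S_1$. Thus \eqref{tn} shows that $E_g(y)=P(y)-T(g-y)$ satisfies
\begin{equation}\label{local}
\|E_g(y)\|_1-\tr E_g(y)\leq2\tr A_\theta(e^{-(g-y)}S_1)+2\tr B_{\theta'}(e^yS_0).
\end{equation}
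Since $\Id\preceq S_0\preceq e^gS_0\preceq e^u\Id$ and these matrices commute, the segment $e^yS_0$, $0\leq y\leq g$, extends to an increasing path from $\Id$ to $e^u\Id$. So \eqref{pair} gives $\int_0^g\tr E_g\leq CL$. By \eqref{local} and Lemma \ref{gauss}(a),
\begin{equation}\label{global}
\int_0^g\|E_g\|_1\leq CL .
\end{equation}
To each $\theta\in\Theta$ attach the list of integers
\[
\Big\lceil\int_{v/4}^v\big(\tr A_\theta(e^{-x}S_1)+\tr B_\theta(e^xS_0)\big)\,dx\Big\rceil,
\]
indexed by the powers $v$ of $1.01$ in $[1,\log\rho]$. As $\log\rho\leq L^2$, the list has $O(\log L)$ entries, and their sum is $O(L)$. Hence there is $\Theta'\subseteq\Theta$ on which the list is constant, with $\log\#\Theta\leq\log\#\Theta'+C(\log L)^2$.

Let $J$ be a maximal $1$-separated set of numbers $g$ associated with pairs in $\Theta'$. Apply Lemma \ref{reflect} with the norm $\|\cdot\|_1/n$, the functional $\tr/n$, $c=\beta/10$ and $\ell=CL/n$. Hypotheses (i)--(iv) follow from Lemma \ref{gauss}(c), \eqref{nonconst}, \eqref{global} and \eqref{local} respectively. The constant in $\ell$ does not depend on $C_1$, so $w\geq100\ell/c$ if $C_1$ is large. We conclude that $\#J\leq\beta^{-C}L/n$. The scales of pairs in $\Theta'$ therefore meet at most $\beta^{-C}L/n$ unit intervals, and the theorem follows. \qed

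\subsection{Distance sets}

\subsubsection{Resonances}\label{secres}

Until the end of Section \ref{secmain}, let $\mu$ be as in Theorem \ref{main}. We may assume that it is supported in the unit ball and that $s=d/2+2\gamma$ with $0<\gamma<1$. Put
\[
n=d+2,\qquad\beta=\alpha^2/20,\qquad e(x)=e^{2\pi ix}.
\]
Constants implied by $\lesssim$ and $\sim$ may depend on $d,\alpha,s,\mu$, while \emph{exponents $C$ remain absolute}. The letter $\eta$ denotes a quantity between $1/d$ and $\alpha^{-C}/d$, which changes finitely many times. We choose $C_0$ so that each such $\eta$ is less than $1/8$.

The parameter $R$ is large, $1\leq\rho\leq R$, and always $K\gtrsim R^{\gamma/15}$. Thus constants and powers of $\log R$ can be absorbed into $K^\eta$. All $(K,\rho)$-bodies will have diameter $\lesssim\rho$. At the cost of a constant factor in $K$, bodies are preserved by translations, by taking unit neighbourhoods, and by linear maps of bounded norm with bounded inverse. Rounding to $\mathbb Z^n$ shows that the Ruzsa triangle inequality and the Pl\"unnecke--Ruzsa inequalities \cite{tv} hold for $N(\cdot)$ up to constants.

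Let $\mathcal F$ be the unitary operator on $L^2(\R^n)$ with kernel $\rho^{-n/2}e(x\cdot y/\rho)$, and let $\res_\rho(\Gamma,\Gamma')$ be the operator norm of $1_\Gamma\mathcal F1_{\Gamma'}$. Call $\Gamma$ \emph{$(K,\rho)$-small} if $N(\Gamma-\Gamma)\leq K\rho^{n/2}$.

\begin{lma}\label{dual}
Let $\Gamma_0,\Gamma_1,\Gamma_2$ be $(K,\rho)$-small Borel sets.
\begin{enumerate}
\item[(a)] If $\res_\rho(\Gamma_0,\Gamma_i)\geq1/K$ for $i=1,2$, then $N(\Gamma_1+\Gamma_2)\leq K^C\rho^{n/2}$.
\item[(b)] If $\Gamma_1$ contains a $(K,\rho)$-body, then $\{\theta\sim1:\res_\rho(\Gamma_0,\theta\Gamma_1)\geq1/K\}$ has measure at most $K^\eta/\rho$.
\end{enumerate}
\end{lma}

\begin{proof}
Choose unit vectors $g_i\in L^2(\Gamma_i)$ such that $q_i=1_{\Gamma_0}|\mathcal Fg_i|^2$ has integral at least $K^{-2}$. Averaging over $z\in\Gamma_0-\Gamma_0$, we find $z$ with $\int q_1(x)q_2(x+z)\,dx\geq K^{-5}\rho^{-n/2}$. After modulating $g_2$ accordingly, Plancherel and Cauchy--Schwarz give
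\[
K^{-5}\rho^{n/2}\leq\rho^n\|\mathcal Fg_1\cdot\mathcal Fg_2\|_2^2=\|g_1*g_2\|_2^2\leq\sup_y\vol\big(\Gamma_1\cap(y-\Gamma_2)\big).
\]
For $V=\Gamma_1\cap(y-\Gamma_2)$, the triangle inequality gives $N(\Gamma_1+\Gamma_2)N(V)\lesssim N(\Gamma_1-\Gamma_1)N(\Gamma_2-\Gamma_2)$. This proves (a). For (b), fix one element $\theta_0$ of the set. By (a), every element $\theta$ satisfies $N(\Gamma_1+(\theta/\theta_0)\Gamma_1)\leq K^C\rho^{n/2}$, and Theorem \ref{dil} applies with $K^C$ in place of $K$.
\end{proof}

\subsubsection{Lifting to a cone}

As in M\"obius geometry, send $x\in\R^d$ to
\[
\tilde x=\Big(x,\frac{1+|x|^2}2,\frac{1-|x|^2}2\Big)\in\R^n .
\]
This is a zero of $\mathcal Q(X)=X\cdot\mathcal JX$, where $\mathcal J=\operatorname{diag}(1,\dots,1,-1,1)$. A \emph{weight} on a Borel set $A\subseteq\operatorname{supp}\mu$ is a Borel function $a:A\to[1/8,4]$. The image $\nu$ of $\mu|_A$ under $x\mapsto a(x)\tilde x$ is a \emph{lift}. All estimates will be uniform over lifts. For $0<\lambda\leq1$ write $\Spec_\lambda\nu=\{\omega:|\hat\nu(\omega)|\geq\lambda\}$.

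The Sobolev inequality on unit balls gives the following. If $\sigma$ is a compactly supported complex measure and $|\hat\sigma|\geq\lambda$ on a bounded set $\Omega$ with unit neighbourhood $\Omega_1$, then
\begin{equation}\label{sob}
\lambda^2N(\Omega)\lesssim\int_{\Omega_1}|\widehat{m\sigma}|^2\qquad\text{for some monomial $m$ of degree at most $n$.}
\end{equation}

\begin{lma}\label{spec}
Let $\nu$ be a lift.
\begin{enumerate}
\item[(a)] $\nu(B)\lesssim r^s$ for balls $B$ of radius $r$, and $\Spec_\lambda\nu$ satisfies {\rm(B3)} with constant $\lesssim\lambda^{-2}$.
\item[(b)] Let $\Omega\subseteq\Spec_\lambda\nu$ be bounded, and suppose that $N\big((\Omega-\Omega)\cap\Spec_{\lambda^2/2}\nu\big)\leq K'N(\Omega)$, where $K'\geq1$. Then some $\Omega'\subseteq\Omega$ satisfies
\[
N(\Omega')\gtrsim\lambda^2N(\Omega),\qquad N(\Omega'-\Omega')\lesssim(K'/\lambda)^CN(\Omega).
\]
\end{enumerate}
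\end{lma}

\begin{proof}
We recover $x$ from $X=a(x)\tilde x$ as $(X_1,\dots,X_d)/(X_{d+1}+X_{d+2})$. This map is Lipschitz near the support of $\nu$, and sends planes into planes of no greater dimension. So the bounds for balls and for neighbourhoods of $\lfloor d/2\rfloor$-planes pass to $\nu$. By covering, the $r$-neighbourhood of a plane of dimension $k=\lfloor d/2\rfloor+\lfloor\alpha d/2\rfloor$ has measure $\lesssim r^{\alpha d/2}$.

Let $\mathcal E$ have semi-axes $r^{t_i}$, where $r\geq1$ and $0\leq t_1\leq\dots\leq t_n\leq1$, and put $t=\sum t_i$. Let $p$ be the supremum of the $\nu$-measures of translates of the dual ellipsoid, which has semi-axes $r^{-t_i}$. By \eqref{sob}, and Plancherel after smoothing on the dual ellipsoid, $N(\mathcal E\cap\Spec_\lambda\nu)\lesssim\lambda^{-2}r^tp$. We must therefore show that $p\lesssim r^{-t/2+n/4-\beta n}$. Covering by balls of radius $1/r$, or by the neighbourhood of a $k$-plane, gives
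\[
p\lesssim r^{n-t-s}\leq r^{n/2+1-t},\qquad p\lesssim r^{-t_{k+1}\alpha d/2}.
\]
If $t_{k+1}\geq\alpha/4$, the geometric mean of these bounds suffices, as $d$ is large. Otherwise $t\leq\alpha n/4+n-k-1\leq n/2-\alpha d/4+2$, and $p\leq1$ suffices.

For (b), keep one point of $\Omega$ from each unit cube meeting it. Since $\nu$ is positive with mass at most $1$, Cauchy--Schwarz gives $\sum_{\omega,\omega'}|\hat\nu(\omega-\omega')|\geq\lambda^2N(\Omega)^2$. So a proportion at least $\lambda^2/2$ of the pairs have their difference in $\Spec_{\lambda^2/2}\nu$. Now round to $\mathbb Z^n$ and use the Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.29]{tv}. Combined with the triangle inequality, it says that if a proportion $\varepsilon$ of the pairs from a finite set $Z$ give at most $K'\#Z$ differences, then some $Z'\subseteq Z$ has $\#Z'\geq\varepsilon\#Z/C$ and $\#(Z'-Z')\leq C(K'/\varepsilon)^C\#Z$.
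\end{proof}

Plancherel bounds the spectrum in a ball of radius $\rho$ by $\lambda^{-2}\rho^{n/2+1-2\gamma}$. The curvature of the cone removes the extra power of $\rho$.

\begin{prop}\label{large}
For every lift $\nu$, every $0<\lambda\leq1$ and every ball $B$ of radius $\rho\geq1$,
\[
N(B\cap\Spec_\lambda\nu)\lesssim\lambda^{-5}\rho^{n/2-\gamma}.
\]
\end{prop}

\begin{proof}
Suppose that the ratio of the two sides is unbounded. It is bounded for bounded $\rho$. So we can find $\nu$, $\lambda$ and a ball $B$ of arbitrarily large radius $R$ whose ratio $\mathcal S\geq1$ is at least half of every ratio arising with radius at most $R$. Put $K=\mathcal SR^\gamma/\lambda$.

Lemma \ref{spec}(b) applies to $\Omega=B\cap\Spec_\lambda\nu$ with $K'\lesssim\lambda^{-5}$. Let $\Gamma$ be the unit neighbourhood of the resulting set $\Omega'$. Then $\Gamma$ is a $(K^C,R)$-body, where (B2) comes from the choice of $\mathcal S$ and (B3) from Lemma \ref{spec}(a). We claim that
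\begin{equation}\label{trace}
\int_{|X|\lesssim1,\ |\mathcal Q(X)|\lesssim1/R}|\check f(X)|^2\,dX\leq\frac{K^\eta}R\qquad\text{for all unit vectors }f\in L^2(\Gamma).
\end{equation}
Granting this, take $m$ from \eqref{sob}, and convolve $m\nu$ with a modulated bump at scale $\sim1/R$ whose Fourier transform has modulus $\sim1$ on $\Gamma$. The result is supported in the region in \eqref{trace}, and its squared $L^2$ norm is $\lesssim R^{n-s}$. By duality,
\[
\lambda^{-1}\mathcal SR^{n/2-\gamma}\lesssim\lambda^2N(\Omega')\lesssim K^\eta R^{n-s-1}=K^\eta R^{n/2-2\gamma}.
\]
This says $K\lesssim K^\eta$, which is false for large $R$.

To prove \eqref{trace}, majorise the region by a multiple of $e^{-\pi|X|^2}\chi(R\mathcal Q(X))$, where $\chi\geq0$ and $\hat\chi$ is bounded and supported in $[-1,1]$. It is then enough to show that
\begin{equation}\label{kernel}
\int_{-R}^R\Big|\iint f(\omega)\overline{f(\omega')}\,k_\tau(\omega-\omega')\,d\omega\,d\omega'\Big|\,d\tau\leq K^\eta,
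\end{equation}
where
\[
k_\tau(\omega)=\int e^{-\pi|X|^2}e\big(\tau\mathcal Q(X)+\omega\cdot X\big)\,dX=c_\tau\exp\Big(\frac{-\pi|\omega|^2}{1+4\tau^2}\Big)\,e\Big(\frac{-\tau\mathcal Q(\omega)}{1+4\tau^2}\Big)
\]
and $|c_\tau|=(1+4\tau^2)^{-n/4}$. The range $|\tau|\leq1$ contributes at most $2$, by Plancherel.

Consider $r\leq|\tau|\leq2r$, with $r\in[1,R]$ dyadic. Cut $\Gamma$ and $f$ into parts $\Gamma_Q$ and $f_Q$ using cubes $Q$ of side $r$. Pairs of cubes more than $r\log R$ apart are negligible, because of the Gaussian factor. For the other pairs, write that factor as an average of characters and expand $\mathcal Q(\omega-\omega')$. This shows that the pair $Q,Q'$ contributes
\[
\lesssim\|f_Q\|_2\|f_{Q'}\|_2\,\res_r(\mathcal J\Gamma_{Q'},\theta\Gamma_Q),\qquad\theta=\frac{2r|\tau|}{1+4\tau^2}\sim1,
\]
and we note that $|d\theta/d\tau|\sim1/r$.

Every $\Gamma_Q$ is $(K^C,r)$-small. Indeed, by (B2) the set $\Gamma+\Gamma-\Gamma$ contains at least $K^{-C}N(\Gamma)r^{-n/2}$ well separated translates of $\Gamma_Q-\Gamma_Q$, while $N(\Gamma+\Gamma-\Gamma)\leq K^CN(\Gamma)$. If the resonance above is ever at least $\kappa$, then bounding it by the Hilbert--Schmidt norm gives $N(\Gamma_Q)\geq\kappa^2K^{-C}r^{n/2}$. So $\Gamma_Q$ is a $((K/\kappa)^C,r)$-body. By Lemma \ref{dual}(b), the resonance is at least $\kappa$ only for a set of $\tau$ of measure at most $(K/\kappa)^\eta$. Integrating over $0<\kappa\leq1$ bounds its integral in $\tau$ by $2K^\eta$. Summing over the nearby pairs and over $r$ costs only a power of $\log R$, which proves \eqref{kernel}.
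\end{proof}

\subsubsection{Structured sets}

Fix $|t|\leq10$ and a large $R$. We have $|x-y|^2-t=\tilde x\cdot\Lambda_t\tilde y$, for a matrix $\Lambda_t$ with bounded norm and bounded inverse. Given sets $A,B$ with weights $a,b$, and $\xi\sim R$, define
\[
\bias_\xi(A,B)=\sup_{|f|,|g|\leq1}\Big|\int_A\int_Bf(x)g(y)\,e\big(\xi a(x)b(y)(|x-y|^2-t)\big)\,d\mu(y)\,d\mu(x)\Big| .
\]
This is symmetric in the two weighted sets. We say that $A$, with its weight, is \emph{$K$-structured} if all the points $Ra(x)\tilde x$, $x\in A$, lie in a $(K,R)$-body $\Gamma_A$. Let $\Gamma_A^+$ be a neighbourhood of $\Gamma_A+\Gamma_A-\Gamma_A-\Gamma_A$ of large constant radius. It is symmetric and $(K^C,R)$-small, and it contains a translate of $\Gamma_A$.

\begin{lma}\label{biaslemma}
We always have $\bias_\xi(A,B)\lesssim R^{-\gamma/14}$. If $\bias_\xi(A,B)\geq1/K$, then:
\begin{enumerate}
\item[(a)] $A$ has a $K^C$-structured subset, with the same weight, of measure at least $K^{-C}$;
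\item[(b)] if $A$ and $B$ are $K$-structured, then $\res_R\big(\Lambda_t\Gamma_B^+,(\xi/R)\Gamma_A^+\big)\geq K^{-C}$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $\nu$ be the lift of $A$, and let $\nu'$ be the image under $\Lambda_t$ of the lift of $B$. Lemma \ref{spec} and Proposition \ref{large} apply to both. Let $\nu_4$ and $\nu_4'$ be the positive measures with Fourier transforms $|\hat\nu|^4$ and $|\hat\nu'|^4$, and let $\sigma$ be the image of $\nu_4$ under dilation by $\xi$. It is supported in a ball of radius $\sim R$. Summing over unit cubes, Proposition \ref{large} gives
\begin{equation}\label{l2}
\sum_Q\sigma(Q)^2\lesssim R^{-n}\int_{|\omega|\leq R}|\hat\nu|^8\lesssim R^{-n/2-\gamma}.
\end{equation}
By H\"older's inequality in $y$ and expansion of the fourth power, $\bias_\xi(A,B)^4\leq\int|\hat\nu'|\,d\sigma$. Hence
\begin{equation}\label{hit}
\sigma(\Spec_\lambda\nu')\geq\lambda\qquad\text{whenever }0<2\lambda\leq\bias_\xi(A,B)^4 .
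\end{equation}
By Cauchy--Schwarz, \eqref{l2} and Proposition \ref{large}, the left side is $\lesssim\lambda^{-5/2}R^{-\gamma}$. This proves the first assertion. From now on let $\lambda=K^{-4}/2$.

For (a), consider the unit cubes which meet $\Spec_\lambda\nu'$ and have $\sigma(Q)\gtrsim\lambda^6R^{-n/2}$, with a small implied constant. By Proposition \ref{large} and \eqref{hit} they carry mass at least $\lambda/2$. So there are $\gtrsim\lambda^2R^{n/2}$ of them, by \eqref{l2}. Apply Lemma \ref{spec}(b) to the part of the spectrum lying in these cubes. We obtain $\gtrsim\lambda^4R^{n/2}$ of them whose union $\Gamma$ is a $(K^C,R)$-body, and $\sigma(\Gamma)\gtrsim\lambda^{10}$. Since $\nu_4$ is the convolution of $\nu$ with a measure of mass at most $1$, some translate of $\xi^{-1}\Gamma$ has $\nu$-measure $\gtrsim\lambda^{10}$. Its preimage in $A$ is the required set.

For (b), the set $\Omega=\operatorname{supp}\sigma\cap\Spec_\lambda\nu'$ has $N(\Omega)\gtrsim\lambda^2R^{n/2}$, and its unit neighbourhood lies in $(\xi/R)\Gamma_A^+$. Let $g$ be $\nu_4'$ smoothed at a small constant multiple of the scale $1/R$. Then $g$ is supported in $R^{-1}\Lambda_t\Gamma_B^+$, we have $|\hat g|\gtrsim\lambda^4$ on $\Omega$, and $\|g\|_2^2\lesssim R^{n/2}$ as in \eqref{l2}. By \eqref{sob}, for some monomial $m$,
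\[
\int_{(\xi/R)\Gamma_A^+}|\widehat{mg}|^2\gtrsim\lambda^{10}R^{n/2}\gtrsim\lambda^{10}\|mg\|_2^2 .
\]
Rescaling gives (b).
\end{proof}

\subsubsection{Proof of Theorem \ref{main}}\label{secmain}

Fix a smooth function $\varphi$ supported in $[1/2,2]$ and write
\[
\mathcal I(A,B)=\int_A\int_B\int\varphi(\xi/R)\,e\big(\xi(|x-y|^2-t)\big)\,d\xi\,d\mu(y)\,d\mu(x).
\]
With $F=\operatorname{supp}\mu$, we will prove that
\begin{equation}\label{goal}
|\mathcal I(F,F)|\lesssim R^{-\gamma/200}
\end{equation}
uniformly for $|t|\leq10$. For larger $|t|$ this is immediate from the decay of $\hat\varphi$. Negative frequencies are handled by conjugation. Thus \eqref{goal} says that the Littlewood--Paley pieces of the law of $|x-y|^2$ decay at a power rate in the supremum norm, so this law has a H\"older continuous density. The density is positive on some interval, and the theorem follows.

The quantity $\mathcal I$ does not involve weights, and we are free to choose them. Given weights $a,b$, replace $\xi$ by $a(x)b(y)\xi$. By Mellin inversion, $ab\,\varphi(ab\xi/R)$ is a superposition of products $a^{iu}b^{iu}$ with bounded total mass. Hence
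\begin{equation}\label{mellin}
|\mathcal I(A,B)|\lesssim\int\bias_\xi(A,B)\,d\xi .
\end{equation}
Here the range of integration is $[R/8,2R]$ if both weights take values in $[1,2]$, and $[R/32,128R]$ in general. Let $m(A,B)$ be the supremum of the bias over the relevant range.

Suppose that $A$ and $B$ are $K^C$-structured. By Lemmas \ref{biaslemma}(b) and \ref{dual}(b), the bias is at least $\kappa$ only on a set of $\xi$ of measure at most $(K/\kappa)^\eta$. Integrating over $\kappa\leq m(A,B)$ shows that, for any fixed absolute constant $C_2$,
\begin{equation}\label{pairs}
|\mathcal I(A,B)|\leq K^\eta\big(m(A,B)+K^{-C_2}\big).
\end{equation}

\emph{Decomposition into pieces.} For Borel $A\subseteq F$, let $q(A)$ be the supremum of $\bias_\xi(A,F)$ over all pairs of weights with values in $[1,2]$ and all $\xi\in[2^{-11}R,2^{11}R]$. Start with a dyadic $K\sim R^{\gamma/15}$, so that $q(F)\leq2/K$ by Lemma \ref{biaslemma}. While the remaining set has $q>1/K$, use Lemma \ref{biaslemma}(a) to remove from it a $K^C$-structured \emph{piece}, with a weight taking values in $[1,2]$, of measure at least $K^{-C}$. Then double $K$ and repeat, until $K>R^2$.

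Let $F_K$ be the set removed at stage $K$. It is a disjoint union of at most $K^C$ pieces, and $q(F_K)\leq2/K$. By \eqref{mellin}, the final remainder contributes $\lesssim R^{-1}$ to $\mathcal I(F,F)$. There are $\lesssim\log R$ stages. By symmetry, \eqref{goal} therefore follows from
\begin{equation}\label{level}
|\mathcal I(F_K,F_{K'})|\lesssim K^{-1/8}\qquad(K'\leq K).
\end{equation}

\emph{Merging pieces.} Let $A_i$ and $B_j$ be the pieces of $F_K$ and $F_{K'}$. Choose $C_2$ so that there are at most $K^{C_2-1}$ pairs $(i,j)$. Call $A_i$ and $B_j$ \emph{adjacent} if $m(A_i,B_j)\geq K^{-C_2}$.

We claim that any union of pieces $A_i$ adjacent to a single $B_j$ becomes $K^C$-structured after a change of weight. Indeed, Lemma \ref{biaslemma}(b) gives $\theta_i\in[1/8,2]$ with $\res_R(\Lambda_t\Gamma_{B_j}^+,\theta_i\Gamma_{A_i}^+)\geq K^{-C}$. By Lemma \ref{dual}(a) and the symmetry of the sets $\Gamma^+_{A_i}$,
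\[
N(\theta_i\Gamma_{A_i}-\theta_{i'}\Gamma_{A_{i'}})\leq K^CR^{n/2}\qquad\text{for all such }i,i' .
\]
There are at most $K^C$ indices, so $\bigcup_i\theta_i\Gamma_{A_i}$ is a $(K^C,R)$-body. Multiplying the weight on $A_i$ by $\theta_i$ proves the claim. The same holds with the two sides exchanged.

As long as there is a $B_j$ whose unused neighbours have total measure at least $K^{-1/4}$, merge these neighbours into a \emph{cluster}. This produces at most $K^{1/4}$ disjoint clusters in $F_K$. Do the same, separately, in $F_{K'}$.

Let $A\subseteq F_K$ and $B\subseteq F_{K'}$ be clusters with their new weights. Splitting each weight into five dyadic ranges gives $m(A,B)\leq25q(F_K)\leq50/K$. By \eqref{pairs}, all pairs of clusters together contribute $\lesssim K^{\eta-1/2}$.

It remains to treat the pairs $(A_i,B_j)$ in which at least one piece lies in no cluster. The adjacent ones have total $\mu\times\mu$ measure at most $2K^{-1/4}$, by the stopping rule, and $m(A_i,B_j)\leq\mu(A_i)\mu(B_j)$. The others have $m(A_i,B_j)<K^{-C_2}$. By \eqref{pairs} these pairs contribute $\lesssim K^\eta(K^{-1/4}+K^{-1})$. This proves \eqref{level}. \qed

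\subsubsection{Proof of Theorem \ref{sets}}\label{secsets}

We adapt Howroyd's proof of Frostman's lemma, see \cite[Theorem 8.17]{mattila}. Fix $s>d/2$. For $r=2^{-k}$, $k\geq1$, give open balls of radius $r$ the cost $r^s$, and plates of width $r$ the cost $r^{\alpha d/2}$. For $f\in C(F)$ let $p(f)$ be the infimum of $\sum c_i\operatorname{cost}(U_i)$ over finite families of such sets, with coefficients $c_i\geq0$, satisfying $\sum c_i1_{U_i}\geq f$ on $F$. Then $p$ is sublinear and vanishes on non-positive functions. The Hahn--Banach theorem gives a measure on $F$ of mass $p(1)$ which assigns to each of these sets at most its cost. By Theorem \ref{main}, we must have $p(1)=0$.

Take a family with $\sum c_i1_{U_i}\geq1$ on $F$ and total cost less than $\varepsilon$, and sort it into classes by type (ball or plate) and by $k$. Every point of $F$ receives weight at least $1/(4k^2)$ from some class. Fix a class, let $c$ be the sum of its coefficients, and take a maximal $2^{-k}$-separated set of the points receiving this weight from it. This set has $\lesssim2^{kd}$ points, and each of its subsets has a proportion at least $1/(4k^2c)$ in a single $U_i$. So it can be covered greedily by $\lesssim k^3c$ members of the class.

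Double the radii and widths of the selected sets. For any $s'>s$ we obtain a cover of $F$ by balls of radii $r_i$ and plates of widths $r_j'$ with
\[
\sum r_i^{s'}+\sum(r_j')^{\alpha d}\lesssim\varepsilon,
\]
where the implied constant does not depend on $\varepsilon$. For each $l\geq1$ choose such a cover with $s'=d/2+1/l$ and sum at most $2^{-l}$. The points lying in a ball of the $l$th cover for infinitely many $l$ form a set of Hausdorff dimension at most $d/2$. Every other point of $F$ lies in a plate of the $l$th cover for all large $l$, and these points form a set of plate dimension at most $\alpha d$. \qed

\subsubsection{Proof of Corollary \ref{cor} and details of Example \ref{sharp}}\label{seccor}

Every $\lfloor d/2\rfloor$-plane is the graph, over some $\lfloor d/2\rfloor$ of the coordinates, of an affine map whose slope is bounded in terms of $d$. So fixing those coordinates to accuracy $r$ confines a plate of width $r$ to a ball of radius $\lesssim r$.

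For the corollary, put $\sigma=(1/2-\alpha)d$. It suffices to find a compact subset of $F$, of dimension greater than $d/2$, whose intersection with any plate of width $r$ can be covered by $\lesssim r^{-\sigma}$ balls of radius $r$. Any $s$-Frostman measure on it with $s>d/2$ is then $\alpha d$-spread.

In case 1, cover $A$ by countably many compact sets $A_i$ of upper box dimension less than $1-2\alpha$. Some set $F\cap(A_{i_1}\times\dots\times A_{i_d})$ has dimension greater than $d/2$, and it has the required property by the first paragraph.

In case 2 we show that $F$ itself works, by Furstenberg's microset argument. Assume that $F\subseteq[0,1)^d$. If the property fails, then for arbitrarily small dyadic $r$ there is a plate of width $r$ containing at least $r^{-\sigma}$ points of $F$ from distinct dyadic cubes of side $r$. Let $m$ be the uniform measure on these points, and put $\sigma'=(1/2-2\alpha)d$. Choose a dyadic cube $Q$, of side $l\in[r,1]$, which maximises $m(Q)/l^{\sigma'}$. Then $m(Q)\geq r^{\sigma'}$, so $Q$ contains at least $r^{\sigma'-\sigma}$ of the points and $l/r\to\infty$. Rescale $Q$ to the unit cube, normalise the restriction of $m$, and pass to a subsequential limit. We obtain a $\sigma'$-Frostman measure on the intersection of a weak tangent with a $\lfloor d/2\rfloor$-plane, contrary to the hypothesis.

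For the example, choose $\max\{s/d,2/5\}<\kappa<\kappa'<1/2$. Following \cite{falconer}, take rapidly increasing integers $q_i$ and let
\[
A=\bigcap_i\big\{x\in[0,1]:\operatorname{dist}(x,q_i^{-1}\mathbb Z)\leq q_i^{-1/\kappa'}\big\}.
\]
Then $\hd A=\kappa'$, so $A$ carries a $\kappa$-Frostman measure $m$. The product $m^d$ is $\kappa d$-Frostman, and it is $\kappa d/2$-spread by the first paragraph and Fubini. For each $i$, the set $D(A^d)$ is covered by $\lesssim q_i^2$ intervals of length $\lesssim q_i^{-1/\kappa'}$, and so it has measure zero.

\begin{thebibliography}{99}

\bibitem{bourgain} J. Bourgain, On the Erd\H os--Volkmann and Katz--Tao ring conjectures, \emph{Geom. Funct. Anal.} \textbf{13} (2003).

\bibitem{biy} W. Burstein, A. Iosevich and A. Yavicoli, Falconer's conjecture through descent and chaining, arXiv:2611.14867.

\bibitem{falconer} K. J. Falconer, On the Hausdorff dimensions of distance sets, \emph{Mathematika} \textbf{32} (1985).

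\bibitem{fraser} J. M. Fraser, Distance sets, orthogonal projections, and passing to weak tangents, \emph{Israel J. Math.} \textbf{226} (2018).

\bibitem{gsv} D. Guo, S. Shamai and S. Verd\'u, Mutual information and minimum mean-square error in Gaussian channels, \emph{IEEE Trans. Inform. Theory} \textbf{51} (2005).

\bibitem{hochman} M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy in $\R^d$, arXiv:1503.09043.

\bibitem{kt} N. H. Katz and T. Tao, Some connections between Falconer's distance set conjecture and sets of Furstenburg type, \emph{New York J. Math.} \textbf{7} (2001).

\bibitem{kk} S. Kittle and C. Kogler, On absolute continuity of inhomogeneous and contracting on average self-similar measures, preprint (2024).

\bibitem{kps} D. Koh, T. Pham and C.-Y. Shen, On the Mattila--Sj\"olin distance theorem for product sets, \emph{Mathematika} \textbf{68} (2022).

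\bibitem{mann} H. B. Mann, A proof of the fundamental theorem on the density of sums of sets of positive integers, \emph{Ann. of Math.} \textbf{43} (1942).

\bibitem{mattila} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{ms} P. Mattila and P. Sj\"olin, Regularity of distance measures and sets, \emph{Math. Nachr.} \textbf{204} (1999).

\bibitem{openai} OpenAI, The Falconer distance conjecture in all dimensions, preprint (2026), github.com/openai/math.

\bibitem{pv} D. P. Palomar and S. Verd\'u, Gradient of mutual information in linear vector Gaussian channels, \emph{IEEE Trans. Inform. Theory} \textbf{52} (2006).

\bibitem{pp} E. A. Palsson and G. Psaromiligkos, Pinned nonempty interior and volumes of simplices, arXiv:2607.20416.

\bibitem{payaro} M. Payar\'o and D. P. Palomar, Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels, \emph{IEEE Trans. Inform. Theory} \textbf{55} (2009).

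\bibitem{sw} P. Shmerkin and H. Wang, On the distance sets spanned by sets of dimension $d/2$ in $\R^d$, arXiv:2112.09044.

\bibitem{tv} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
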